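\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\EC}{\widetilde{\mathcal{C}}}
\newcommand{\Ax}{\mathcal{A}}
\DeclareMathOperator{\sgn}{sgn}

\title{Free Groups, Strong Inversions, and Heegaard Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the smooth equivariant concordance group of strongly invertible knots contains a nonabelian free subgroup. Moreover, such a subgroup exists inside the kernel of the map to topological equivariant concordance, and it can be chosen to consist of ribbon knots with trivial Alexander polynomial. We obtain free subgroups in the analogous kernels for string links on at least two strands and for homology cylinders over almost every surface. The argument resembles the strategy of Dai, Hedden, and Mallick, in which a Floer-theoretic invariant of a symmetry is located in a partial order by means of elementary cobordisms. Our main tool is a monotonicity theorem which traps a topologically trivial tangle between two nonzero powers of a full twist.
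\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Let $K$ be a knot in $S^3$ equipped with a strong inversion $\rho$; that is, an orientation-preserving involution of $S^3$ which preserves $K$ and reverses its orientation. One can then ask whether $K$ bounds a slice disk that respects the symmetry. Sakuma \cite{Sakuma} organized this question into the \emph{equivariant concordance group} $\EC$ (see also \cite{BI}). The connected sum of two strongly invertible knots depends on their order along the axis, so there is no evident reason for $\EC$ to be commutative. Di Prisa \cite{DiPrisa} showed that it is not, and Di Prisa and Framba \cite{DF} used Milnor invariants to show that it is not solvable. This leaves the question of whether $\EC$ contains a nonabelian free group, which to our knowledge has remained open.

The obstructions of \cite{DiPrisa, DF} are topological in nature, so they give no information about the kernel of the forgetful map
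\[
\EC \longrightarrow \EC^{\,\mathrm{top}}
\]
to the locally flat version of the group. Floer theory does see this kernel; see for instance the work of Dai, Mallick, and Stoffregen \cite{DMS}. Recently Dai, Mallick, and Taniguchi \cite{DMT} sought an analogue of Endo's theorem \cite{Endo} for the coarser relation of isotopy-equivariant concordance. Their result concerns words in a family of knots whose abelianization is nontrivial. We do not know of any earlier proof that the kernel above is nonabelian. Our main theorem treats all words at once:

\begin{theorem}\label{thm:main}
There are two strongly invertible knots $K_a$ and $K_b$, each topologically equivariantly slice and of Alexander polynomial one, which freely generate a free subgroup of $\EC$. In fact, no nontrivial reduced word in $K_a$ and $K_b$ is equivariantly concordant to the unknot in any smooth $\Z/2\Z$-homology cobordism, for any smooth involution on that cobordism.
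\end{theorem}

\noindent
Passing to commutators removes every non-equivariant obstruction as well:

\begin{corollary}\label{cor:ribbon}
The kernel of $\EC \rightarrow \EC^{\,\mathrm{top}}$ contains a free subgroup of infinite rank, all of whose elements are represented by ribbon knots with Alexander polynomial one.
\end{corollary}

The same examples apply to two other families of groups. Let $\mathcal{C}(m)$ be the smooth concordance group of $m$-component string links \cite{LeDimet, HL}. For $m \geq 3$ this contains the pure braid group, and hence free subgroups, but a nontrivial pure braid is never topologically slice. The group $\mathcal{C}(2)$ is not solvable by \cite{DF}.

\begin{theorem}\label{thm:string}
For every $m \geq 2$, the subgroup of $\mathcal{C}(m)$ formed by topologically slice string links contains a nonabelian free group.
\end{theorem}

\noindent
This fails for $m = 1$, as $\mathcal{C}(1)$ is the knot concordance group.

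Next, let $\mathcal{H}_{g,n}$ be the smooth homology cobordism group of homology cylinders over the oriented surface $\Sigma_{g,n}$ of genus $g$ with $n$ boundary components \cite{Levine}. Cha, Friedl, and Kim \cite{CFK} showed that the map to the topological version has an infinite-rank abelian subgroup in its kernel.

\begin{theorem}\label{thm:cyl}
Suppose that $\chi(\Sigma_{g,n}) < 0$ and $(g,n) \neq (1,1)$. Then the kernel of $\mathcal{H}_{g,n} \rightarrow \mathcal{H}_{g,n}^{\mathrm{top}}$ contains a nonabelian free group.
\end{theorem}

Our method resembles the work of Dai, Hedden, and Mallick on corks \cite{DHM}. They assign to an involution a Floer-theoretic class in a partially ordered group. Since this class is hard to calculate, they prove that it is monotone under certain elementary cobordisms and use these to compare it with the classes of Brieskorn spheres. The resulting inequalities are enough to prove linear independence. Their invariants themselves cannot be used here, because they take values in an abelian group. Our argument also involves an order, monotonicity, and comparison with a standard family, but without the requirement that the invariant be a homomorphism.

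Concretely, we use the symmetry to pass from a strongly invertible knot to a three-component string link in a branched cover. The Ozsv\'ath--Szab\'o invariant $\tau$ defines a bi-invariant preorder $\preceq$ on such string links (Definition~\ref{def:order}). Let $\alpha$ be the right-handed full twist on the first two strands, and let $A(J)$ be obtained from the trivial string link by tying those two strands together into a knot $J$. Define $\beta$ and $B(J)$ in the same way using the last two strands.

\begin{theorem}\label{thm:mono}
For any knot $J$, we have
\[
\alpha^{-2\tau(J)+1} \preceq A(J) \preceq \alpha^{-2\tau(J)-1}
\quad \text{and} \quad
\beta^{-2\tau(J)+1} \preceq B(J) \preceq \beta^{-2\tau(J)-1}.
\]
\end{theorem}

\noindent
If $J$ is topologically slice and $\tau(J) \neq 0$, then $A(J)$ is topologically trivial, yet it is trapped between two twists of the same sign. Any word in $A(J)$ and $B(J)$ is consequently trapped between two braids. The relevant closures of these braids are two-bridge knots, which serve as our standard family.

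Two ingredients have close precedents. Theorem~\ref{thm:mono} follows from Hedden's computation for Whitehead doubles \cite{Hedden} by a saddle-move argument in the spirit of Livingston and Naik \cite{LN}. Lewark and Zibrowius \cite{LZ} prove a sharper statement of the same kind for the Rasmussen invariant. The passage to a sublink of a branched cover is an instance of the covering link calculus of Cochran and Orr \cite{CO} and Cha and Kim \cite{CK}. The new points are the choice of examples and the use of two-sided inequalities to detect every word in a free group.

Everything below is smooth unless stated otherwise. We write $\ff = \Z/2\Z$ and $I = [0,1]$, and $-J$ denotes the reversed mirror of $J$.

\subsection{Examples and definitions}\label{sec:1.1}
Let $\Ch = \C \cup \{\infty\}$ and write
\[
S^3 = B_0 \cup (\Ch \times I) \cup B_1,
\]
where $B_i$ is the cone on $\Ch \times \{i\}$ with vertex $v_i$. The \emph{suspension} of a finite set $P \subset \Ch$ is the union of $P \times I$ with the two cones on $P$. The suspension of $\{0, \infty\}$ is an unknot $\Ax$, which we call the \emph{axis}; denote its two edges by $e_0$ and $e_\infty$. Let $\Gamma_n$ be the suspension of the $n$-th roots of unity. For $d \mid n$, the map $z \mapsto z^d$ induces a cyclic cover $S^3 \rightarrow S^3$ branched along $\Ax$, under which $\Gamma_n$ is the preimage of $\Gamma_{n/d}$. Note that $\Gamma_2$ is an unknot. It has the strong inversion $\rho$ induced by $z \mapsto -z$.

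Suppose that a disk $D$ meets a tangle transversely in two points. In a neighborhood $D \times [-1,1]$, the two strands form the edges of a strip. To \emph{tie $J$ along $D$} is to replace the core of this strip by the long knot $J$, using the zero framing. Equivalently, one replaces a tubular neighborhood of $\partial D$ by the exterior of $J$, as in the satellite construction.

Let $\zeta = e^{2\pi i/8}$, and call the edge of $\Gamma_8$ over $\zeta^j$ \emph{strand $j$}. For $k \in \{1,2\}$ and $j \in \Z/8\Z$, let $s_{k,j} \subset \C \times I$ be the straight segment from $(\zeta^j, 1/3)$ to $(\zeta^{j+k}, 2/3)$. These segments miss the axis.

For fixed $k$, they are also pairwise disjoint. Indeed, where two of their projections to $\C$ share an endpoint, the heights are $1/3$ and $2/3$. The only other crossings of the projections are between $s_{2,j}$ and $s_{2,j+1}$, and there the first has height greater than $1/2$ while the second has height less than $1/2$.

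Let $D_{k,j}$ be a thin neighborhood of $s_{k,j}$ in the plane spanned by $s_{k,j}$ and the horizontal direction perpendicular to it. For fixed $k$, we take these disks to be disjoint from each other and from $\Ax$, and to be permuted by the rotation $z \mapsto \zeta z$. The disk $D_{k,j}$ meets $\Gamma_8$ once on strand $j$ and once on strand $j+k$.

\begin{definition}\label{def:words}
Fix a knot $J$ with $\tau(J) > 0$ and $\Delta_J = 1$, such as the untwisted positive Whitehead double of the right-handed trefoil.
\begin{enumerate}
\item Let $\Gamma_8(a)$ be obtained from $\Gamma_8$ by tying $J$ along all eight disks $D_{1,j}$. Define $\Gamma_8(b)$ in the same way using the disks $D_{2,j}$.
\item Let $\Gamma_8(a^{-1})$ and $\Gamma_8(b^{-1})$ be their reflections under $t \mapsto 1-t$ in the $I$-coordinate.
\item For a word $w$ in $a^{\pm 1}$ and $b^{\pm 1}$, let $\Gamma_8(w)$ be obtained by stacking the corresponding copies of $\Ch \times I$ from bottom to top.
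\end{enumerate}
The graph $\Gamma_8(w)$ is invariant under $z \mapsto \zeta z$. Let $K(w)$ be its quotient by $\Z/4\Z$, which is a knot with strong inversion $\rho$. Let $\Gamma_1(w)$ be its quotient by $\Z/8\Z$, and let $\theta(w) = \Ax \cup \Gamma_1(w)$.
\end{definition}

\noindent
The knots of Theorem~\ref{thm:main} are $K_a = K(a)$ and $K_b = K(b)$. Each is obtained from the unknot $\Gamma_2$ by tying $J$ along two disks that are exchanged by $\rho$.

Our argument needs an actual involution on the cobordism, so it does not apply to isotopy-equivariant concordance. We leave open the following:

\begin{question}
Does the isotopy-equivariant concordance group of \cite{DMT} contain a nonabelian free subgroup? Does Theorem~\ref{thm:cyl} hold for the once-punctured torus?
\end{question}

\subsection{Organization}
Section~\ref{sec:2} reviews $\EC$ and shows that our examples are topologically trivial. Section~\ref{sec:3} lists the Floer-theoretic input. In Section~\ref{sec:4} we define the preorder and prove Theorem~\ref{thm:mono}. Section~\ref{sec:5} converts an equivariant concordance into concordances of ordinary knots. The remaining theorems are proved in Section~\ref{sec:6}.

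\section{The equivariant concordance group}\label{sec:2}

A \emph{direction} on a strongly invertible knot is a choice of one of the two arcs into which the knot divides the axis, together with an orientation of that arc. Two directed knots are summed by joining the endpoint of the first arc to the initial point of the second. The group $\EC$ consists of directed knots modulo concordances which are invariant under an involution of $S^3 \times I$ and respect the directions. The inverse of a class is represented by the mirror image with its direction reversed. See \cite{Sakuma, BI}.

We will obstruct the following weaker relation, in which directions play no role.

\begin{definition}\label{def:conc}
A \emph{homology equivariant concordance} from $K(w)$ to the unknot is a triple $(X, \rho_X, C)$, where:
\begin{enumerate}
\item $X$ is an oriented $\ff$-homology cobordism from $S^3$ to $S^3$;
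\item $\rho_X$ is an involution of $X$ restricting to $\rho$ at both ends; and,
\item $C \subset X$ is a $\rho_X$-invariant annulus from $K(w)$ to $\Gamma_2$.
\end{enumerate}
\end{definition}

Direct each $K(w)$ by the edge $e_0$, oriented upwards. Then the equivariant connected sum is given by stacking, and inversion is given by reflection in the $I$-coordinate. Hence $w \mapsto [K(w)]$ is a homomorphism from the free group $F_2 = \langle a, b \rangle$ to $\EC$.

\begin{lemma}\label{lem:top}
Every $K(w)$ has Alexander polynomial one and is topologically equivariantly slice.
\end{lemma}

\begin{proof}
The knot $K(w)$ is obtained from the unknot by satellite operations with companions $J$ and $-J$. The first claim thus follows from the satellite formula for the Alexander polynomial.

Since $\Delta_J = 1$, the long knot $J$ is concordant to the trivial arc by a locally flat concordance with a normal bundle \cite{FQ}. Taking two parallel copies shows that tying $\pm J$ along a disk $D$ is undone by a locally flat concordance supported in $(D \times [-1,1]) \times I$. The disks used to build $K(w)$ miss the axis and are exchanged in pairs by $\rho$. We may therefore perform these concordances symmetrically, using the product involution on $S^3 \times I$.
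\end{proof}

\section{Floer-theoretic overview}\label{sec:3}

\subsection{The invariant $\tau$}
We use the following facts about the integer-valued invariant $\tau$, which does not depend on the orientation of the knot. The first three are due to Ozsv\'ath and Szab\'o \cite{OS}.
\begin{enumerate}
\item[(T1)] We have $\tau(K \# K') = \tau(K) + \tau(K')$ and $\tau(-K) = -\tau(K)$. If $K$ and $K'$ cobound a connected oriented surface of genus $g$ in $S^3 \times I$, then $|\tau(K) - \tau(K')| \leq g$.
\item[(T2)] If $K$ bounds a disk in a rational homology ball, then $\tau(K) = 0$. Hence knots which are concordant in a rational homology cobordism have the same $\tau$.
\item[(T3)] If $K$ is alternating, then $\tau(K) = -\sigma(K)/2$.
\end{enumerate}

Let $D_\pm(J,N)$ be the $N$-twisted Whitehead double of $J$ with positive or negative clasp. It bounds the plumbing of a Hopf band with an annulus of core $J$ and framing $N$. Hedden \cite{Hedden} proved the first half of the next statement, and the second half follows by mirroring.
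\begin{enumerate}
\item[(T4)] If $N < 2\tau(J)$, then $\tau(D_+(J,N)) = 1$. If $N > 2\tau(J)$, then $\tau(D_-(J,N)) = -1$.
\end{enumerate}
In particular, the Whitehead double suggested in Definition~\ref{def:words} has $\tau = 1$.

\subsection{A standard family}\label{sec:3.2}
Fix points $p_1 < p_2 < p_3$ in $\R \subset \C$, and set $p_4 = \infty$. We consider string links $L \subset \C \times I$ whose $i$-th strand joins $(p_i, 0)$ to $(p_i, 1)$, for $i = 1,2,3$. Products are formed by stacking from bottom to top.

Given two-strand tangles $T_0 \subset B_0$ and $T_1 \subset B_1$ with endpoints $p_1, \ldots, p_4$, we write
\[
\langle T_0, L, T_1 \rangle = T_0 \cup L \cup (\{\infty\} \times I) \cup T_1 \subset S^3.
\]
Let $E_0$ be the crossingless tangle in $B_0$ which joins $p_2$ to $p_3$ and $p_4$ to $p_1$. Let $E_1$ be the crossingless tangle in $B_1$ which joins $p_1$ to $p_2$ and $p_3$ to $p_4$. Here, crossingless means that the arcs lie in the cone on $\R \cup \{\infty\}$. Note that $\langle E_0, \beta^t, E_1 \rangle$ is the unknot for every $t$, since the twists can be undone at $E_0$.

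\begin{lemma}\label{lem:2bridge}
If $c_1, \ldots, c_{2g}$ are nonzero integers, then
\[
\tau \big( \langle E_0, \alpha^{c_1} \beta^{c_2} \cdots \alpha^{c_{2g-1}} \beta^{c_{2g}}, E_1 \rangle \big) = -\frac{1}{2} \sum_{i=1}^{2g} \sgn c_i.
\]
\end{lemma}

\begin{proof}
This is a two-bridge knot presented as a four-plat with even entries. It is alternating, and it bounds a linear plumbing of unknotted annuli with framings $c_1, \ldots, c_{2g}$ \cite[Chapter 12]{BZ}. The symmetrized Seifert matrix is tridiagonal, with diagonal entries $2c_i$ and off-diagonal entries $\pm 1$. Diagonalizing it over $\mathbb{Q}$ gives the entries
\[
d_1 = 2c_1, \qquad d_i = 2c_i - 1/d_{i-1}.
\]
By induction, $|d_i| > 1$ and $\sgn d_i = \sgn c_i$. The signature is therefore $\sum \sgn c_i$, and (T3) gives the claim.
\end{proof}

\section{Cobordisms and monotonicity}\label{sec:4}

\subsection{The preorder}
We call a pair $(T_0, T_1)$ \emph{admissible} if its closure of the trivial string link is a knot which traverses the second strand in the direction opposite to the first and third. The same then holds for the closure of any string link. The pair $(E_0, E_1)$ is admissible.

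\begin{definition}\label{def:order}
For three-component string links $L$ and $L'$, we write $L \preceq L'$ if
\[
\tau(\langle T_0, L, T_1 \rangle) \leq \tau(\langle T_0, L', T_1 \rangle)
\]
for every admissible pair $(T_0, T_1)$.
\end{definition}

This relation is reflexive and transitive. Absorbing a string link into $T_0$ or $T_1$ preserves admissibility, so $L \preceq L'$ implies $MLN \preceq ML'N$ for all string links $M$ and $N$. It follows that inequalities may be multiplied.

\subsection{Elementary cobordisms}
Recall that $A(J)$ and $B(J)$ are obtained from the trivial string link by tying $J$ along horizontal disks, which we take to be neighborhoods of $[p_1, p_2]$ and $[p_2, p_3]$, respectively.

\begin{lemma}\label{lem:saddle}
Let $(T_0, T_1)$ be admissible, let $J$ be any knot, and let $N \in \Z$. For either sign of the clasp, there is a genus-one cobordism in $S^3 \times I$ between
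\[
\langle T_0, \alpha^{-N}, T_1 \rangle \,\#\, D_\pm(J,N) \quad \text{and} \quad \langle T_0, A(J), T_1 \rangle.
\]
The same holds with $\beta$ and $B(J)$ in place of $\alpha$ and $A(J)$.
\end{lemma}

\begin{proof}
Let $K' = \langle T_0, \alpha^{-N}, T_1 \rangle$. Just below the twist region, the first two strands are the edges of a short flat strip $S$. By admissibility, they are oriented as the boundary of $S$. Let $R$ be an annulus with core $J$ and framing $N$, separated from $K'$ by a sphere. Cutting the Hopf band in the Seifert surface of $D_\pm(J,N)$ gives an oriented saddle move from $D_\pm(J,N)$ to $\partial R$.

Now form the connected sum of the cores of $S$ and $R$. To do this, use a band $Q$ which crosses the separating sphere once and meets both surfaces perpendicularly. Thicken $Q$ across the width of $S$ and $R$ to obtain $Q \times [0,1]$. Surgery along this thickened band replaces $S$ by a strip with core $J$ and framing $N$. The $N$ twists cancel those of $\alpha^{-N}$, so the resulting knot is $\langle T_0, A(J), T_1 \rangle$.

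On the level of boundaries, this surgery consists of two oriented saddle moves, along $Q \times \{0\}$ and $Q \times \{1\}$. The first is a connected sum of $K'$ with a component of $\partial R$. We may perform this connected sum away from the Hopf band, before cutting. Thus two saddle moves lead from $K' \# D_\pm(J,N)$ to $\langle T_0, A(J), T_1 \rangle$: the cut, and the move along $Q \times \{1\}$. Since both ends are knots, the trace is connected of genus one. The argument for $B(J)$ is identical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Fix an admissible pair and suppress it from the notation. By Lemma~\ref{lem:saddle} and (T1),
\[
\big| \tau\langle A(J) \rangle - \tau\langle \alpha^{-N} \rangle - \tau(D_\pm(J,N)) \big| \leq 1.
\]
Take the positive clasp and $N = 2\tau(J) - 1$. Then (T4) gives $\tau\langle A(J) \rangle \geq \tau\langle \alpha^{-N} \rangle$. Taking the negative clasp and $N = 2\tau(J) + 1$ instead gives $\tau\langle A(J) \rangle \leq \tau\langle \alpha^{-N} \rangle$. The same argument applies to $B(J)$.
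\end{proof}

\section{Branched covers and concordance}\label{sec:5}

\subsection{The covering string link}
Let $L(w) \subset \C \times I$ be the string link formed by strands $0$, $1$, and $3$ of $\Gamma_8(w)$. The chords $[\zeta^0, \zeta^1]$ and $[\zeta^1, \zeta^3]$ form an embedded arc in $\C$. We fix a compactly supported diffeomorphism of $\C$ taking them to $[p_1, p_2]$ and $[p_2, p_3]$, and use it to view $L(w)$ as a string link in the sense of Section~\ref{sec:3.2}.

Let $w(A,B)$ be the string link obtained from $w$ by the substitutions
\[
a^{\pm 1} \mapsto A(\pm J) \quad \text{and} \quad b^{\pm 1} \mapsto B(\pm J).
\]

\begin{lemma}\label{lem:lift}
The string link $L(w)$ is obtained from $w(A,B)$ by tying local knots into its strands.
\end{lemma}

\begin{proof}
It suffices to treat a single letter, and by reflection we may assume that it is $a$ or $b$. Consider what happens to each disk when the other five strands are deleted. A disk meeting no remaining strand contributes nothing. A disk meeting one remaining strand contributes a local knot, which we may shrink and slide out of the way.

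In the subset $\{0,1,3\}$ of $\Z/8\Z$, the only pair of the form $(j, j+1)$ is $(0,1)$, and the only pair of the form $(j, j+2)$ is $(1,3)$. Thus exactly one disk meets two remaining strands: $D_{1,0}$ for the letter $a$, and $D_{2,1}$ for the letter $b$. This disk is a graph over a thin neighborhood of the corresponding chord, so a vertical isotopy makes it horizontal. It therefore contributes $A(J)$ or $B(J)$, respectively.
\end{proof}

\subsection{Lifting a concordance}
We record a standard fact about covers; compare \cite{CG}.

\begin{lemma}\label{lem:cover}
Let $X$ be an $\ff$-homology cobordism from $S^3$ to $S^3$, and let $F \subset X$ be an annulus joining $\Ax$ to $\Ax$. For $r$ a power of two, the $r$-fold cyclic cover of $X$ branched along $F$ exists and is an $\ff$-homology cobordism from $S^3$ to $S^3$.
\end{lemma}

\begin{proof}
Let $E$ be the exterior of $F$, and let $E'$ be its intersection with either end of $X$. Then $H_*(E, E'; \ff) = 0$, so $H^*(E, E'; \Z/r\Z) = 0$. The character sending a meridian to $1 \in \Z/r\Z$ thus extends over $E$ and defines the cover.

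The augmentation ideal of $\ff[\Z/r\Z]$ is nilpotent. Hence the relative chain complex of the cover of $(E, E')$ has a finite filtration whose quotients are copies of $C_*(E, E'; \ff)$, and so it is acyclic. Filling in the branch locus preserves this property. Both ends are $S^3$ because $\Ax$ is unknotted.
\end{proof}

\begin{proposition}\label{prop:transfer}
Suppose that there is a homology equivariant concordance from $K(w)$ to the unknot. Then for every admissible pair,
\[
\tau(\langle T_0, L(w), T_1 \rangle) = \tau(\langle T_0, L(1), T_1 \rangle),
\]
where $L(1)$ is the trivial string link.
\end{proposition}

\begin{proof}
Let $(X, \rho_X, C)$ be the concordance. We call the end containing $K(w)$ the incoming end.

\emph{The fixed set.} Let $F$ be the fixed set of $\rho_X$. By Smith theory \cite{Bredon}, $F$ has trivial $\ff$-homology relative to its intersection with either end. Since $\rho_X$ preserves orientation, $F$ is an annulus. The same reasoning applied to $C$ shows that $C \cap F$ consists of two arcs $\gamma_0$ and $\gamma_1$, each running from one end to the other. Label them so that $\gamma_i$ begins at $v_i$. These arcs cut each of $C$ and $F$ into two rectangles.

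The maps $(z,t) \mapsto (1/z, t)$ and $(z,t) \mapsto (\bar z, 1-t)$ preserve $\Gamma_2$ and the orientation of $S^3$, and they commute with $\rho$. Using them to change the identification of the outgoing end, we may assume that $\gamma_i$ ends at $v_i$, and that one rectangle $F_\infty \subset F$ contains the edge $e_\infty$ at both ends.

\emph{Neighborhoods of the arcs.} Apply the equivariant tubular neighborhood theorem, first to $\gamma_i \subset C$ and then to $C \subset X$. This identifies a neighborhood of $\gamma_i$ with $B_i \times \gamma_i$ in such a way that $\rho_X$, $F$, and $C$ are all products. We may take this identification to be the standard one at the incoming end.

At the outgoing end, we may take it to differ from the standard one by a rotation of $B_i$. This rotation preserves the diameter $\Gamma_2 \cap B_i$ and the radius $e_\infty \cap B_i$, so it is either the identity or $\rho$.

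\emph{The cover.} Let $\widetilde X$ be the four-fold cover of $X$ branched along $F$, as in Lemma~\ref{lem:cover}. The preimage of $C$ meets the incoming end in $\Gamma_8(w)$ and the outgoing end in $\Gamma_8$. Over $B_i \times \gamma_i$, it is the product of $\gamma_i$ with the cone on the eighth roots of unity. The rest of $C$ consists of two rectangles disjoint from $F$, and these lift to eight disjoint rectangles $R_j$. We label them so that $R_j$ contains strand $j$ of $\Gamma_8(w)$. Since this strand has both of its endpoints at $\zeta^j$, the rectangle $R_j$ meets the boundaries of both $B_0 \times \gamma_0$ and $B_1 \times \gamma_1$ over the point $\zeta^j$.

At the outgoing end of $\widetilde X$, the product structure on $B_i \times \gamma_i$ differs from the standard coordinates on $B_i$ by multiplication by some $\zeta^{m_i}$. Each $R_j$ meets this end in a single vertical strand of $\Gamma_8$, so $\zeta^{m_0} = \zeta^{m_1}$. After rotating the outgoing end, we may assume that both are equal to one.

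\emph{The concordance.} Now take the union of $R_0$, $R_1$, $R_3$, the lift of the part of $F_\infty$ lying outside the $B_i \times \gamma_i$, and the surfaces $T_i \times \gamma_i \subset B_i \times \gamma_i$. This is an embedded annulus in $\widetilde X$ from $\langle T_0, L(w), T_1 \rangle$ to $\langle T_0, L(1), T_1 \rangle$. As $\widetilde X$ is a rational homology cobordism, (T2) completes the proof.
\end{proof}

\section{Results and computations}\label{sec:6}

\subsection{Words in two tangles}
We now show that the inequalities of Theorem~\ref{thm:mono} determine $\tau$ exactly for suitable closures. Let $h = \tau(J) > 0$. Write $A^n$ for the product of $n$ copies of $A(J)$ if $n \geq 0$, and for the product of $|n|$ copies of $A(-J)$ if $n < 0$. Define $B^n$ similarly. Multiplying the inequalities for $J$, or those for $-J$, gives
\begin{equation}\label{eq:sandwich}
\alpha^{-2hn + |n|} \preceq A^n \preceq \alpha^{-2hn - |n|}
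\quad \text{and} \quad
\beta^{-2hn + |n|} \preceq B^n \preceq \beta^{-2hn - |n|}.
\end{equation}
If $n \neq 0$, then both of the exponents $-2hn \pm |n|$ are nonzero and have sign $-\sgn n$.

\begin{lemma}\label{lem:words}
Let $w = a^{n_1} b^{n_2} \cdots a^{n_{2g-1}} b^{n_{2g}}$, where $g \geq 1$ and $n_i \neq 0$ for $i < 2g$. If $|t| > (2h+1)|n_{2g}|$, then
\[
\tau\big( \langle E_0, w(A,B)\beta^t, E_1 \rangle \big) = \frac{1}{2} \Big( \sum_{i=1}^{2g-1} \sgn n_i - \sgn t \Big).
\]
\end{lemma}

\begin{proof}
Set $c_i^\pm = -2hn_i \pm |n_i|$ for $i < 2g$, and set $c_{2g}^\pm = -2hn_{2g} \pm |n_{2g}| + t$. Multiplying the inequalities \eqref{eq:sandwich}, we obtain
\[
\alpha^{c_1^+} \beta^{c_2^+} \cdots \beta^{c_{2g}^+} \;\preceq\; w(A,B)\beta^t \;\preceq\; \alpha^{c_1^-} \beta^{c_2^-} \cdots \beta^{c_{2g}^-}.
\]
All of the $c_i^\pm$ are nonzero. Their signs are $-\sgn n_i$ for $i < 2g$ and $\sgn t$ for $i = 2g$. By Lemma~\ref{lem:2bridge}, the closures of the two outer braids therefore have the same $\tau$, and it is the claimed value.
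\end{proof}

\begin{example}
Let $w = aba^{-1}b^{-1}$ and $h = 1$, and take $t = -4$. Then
\[
\alpha^{-1}\beta^{-1}\alpha^{3}\beta^{-1} \;\preceq\; w(A,B)\beta^{-4} \;\preceq\; \alpha^{-3}\beta^{-3}\alpha\beta^{-3}.
\]
The closures of both outer braids have $\tau = 1$. Hence the closure of $w(A,B)\beta^{-4}$ has $\tau = 1$, while the closure of $\beta^{-4}$ is the unknot. This already shows that $A(J)$ and $B(J)$ do not commute in $\mathcal{C}(3)$.
\end{example}

\subsection{Strongly invertible knots}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:top}, the knots $K_a$ and $K_b$ have the stated topological properties. Let $w$ be a nontrivial reduced word, and suppose that there is a homology equivariant concordance from $K(w)$ to the unknot.

First assume that $w$ begins with $a^{\pm 1}$. Then $w$ has the form in Lemma~\ref{lem:words}, where $n_{2g} = 0$ if $w$ ends with $a^{\pm 1}$. For $t \in \Z$, let $E_1^t$ be the tangle obtained by absorbing $\beta^t$ into $E_1$. The pair $(E_0, E_1^t)$ is admissible, and its closure of the trivial string link is the unknot. Proposition~\ref{prop:transfer} therefore gives
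\[
\tau(\langle E_0, L(w), E_1^t \rangle) = 0 \quad \text{for all } t.
\]
By Lemma~\ref{lem:lift}, we have
\[
\langle E_0, L(w), E_1^t \rangle = \langle E_0, w(A,B)\beta^t, E_1 \rangle \,\#\, K',
\]
where $K'$ is a sum of local knots which does not depend on $t$. Thus $\tau(\langle E_0, w(A,B)\beta^t, E_1 \rangle)$ is independent of $t$. However, Lemma~\ref{lem:words} shows that its values for $t \ll 0$ and $t \gg 0$ differ by one. This is a contradiction.

Now assume that $w$ begins with $b^{\pm 1}$. We may take $p_1, p_2, p_3$ to be $-1, 0, 1$. Rotating $\C$ through the angle $\pi$ exchanges $\alpha$ with $\beta$ and $A(\pm J)$ with $B(\pm J)$, and it preserves admissibility. The preceding argument then applies to the rotated closures.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ribbon}]
The commutator subgroup of $F_2$ is free of infinite rank. If $w$ lies in this subgroup, then as an ordinary knot, $K(w)$ is a connected sum of copies of $K_a \# -K_a$ and $K_b \# -K_b$. It is therefore ribbon. The claim follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:top}.
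\end{proof}

\subsection{String links and homology cylinders}
Both of the remaining theorems rely on the following observation.

\begin{lemma}\label{lem:theta}
Let $w$ be a nontrivial reduced word. Then $\theta(w)$ is not concordant to $\theta(1)$, by a concordance respecting the labels of the edges and vertices, in any homology cobordism from $S^3$ to $S^3$.
\end{lemma}

\begin{proof}
Given such a concordance, form the double cover branched along the annulus swept out by $\Ax$. By Lemma~\ref{lem:cover}, this is an $\ff$-homology cobordism. The rectangle swept out by the third edge lifts to an annulus from $K(w)$ to $\Gamma_2$ which is invariant under the covering involution. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:string}]
The edges $e_0$ and $\Gamma_1(w)$ meet $\C \times I$ in a two-component string link $S(w)$. Since products and inverses in $\mathcal{C}(2)$ are given by stacking and reflection, $w \mapsto [S(w)]$ is a homomorphism. Each $S(w)$ is topologically slice, by the proof of Lemma~\ref{lem:top}.

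A smooth concordance from $S(w)$ to the trivial string link extends, by products, to a concordance from $\theta(w)$ to $\theta(1)$ in $S^3 \times I$. Lemma~\ref{lem:theta} thus shows that the homomorphism is injective. For $m > 2$, add $m-2$ trivial strands. The resulting map $\mathcal{C}(2) \rightarrow \mathcal{C}(m)$ is injective, since deleting those strands gives a left inverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
Let $P \subset \Ch$ be the complement of small open disks around $0$, $1$, and $\infty$. The graph $\theta(w)$ is obtained from $\theta(1)$ by tying $\pm J$ along one disk for each letter of $w$. We may assume that the boundaries of these disks lie in the interior of $P \times I$.

We claim that $\Sigma = \Sigma_{g,n}$ embeds in $S^3 - \theta(1)$ so as to contain $P \times \{1/2\}$. We treat three cases:
\begin{enumerate}
\item If $g = 0$, then $n \geq 3$. Enlarge $P$ by a collar and remove $n-3$ disks from the collar.
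\item If $g = 1$, then $n \geq 2$. Attach a band joining two boundary components of $P$, so as to obtain an orientable surface, and remove $n-2$ disks from the band.
\item If $g \geq 2$, start with the genus-two surface bounding $P \times [1/2, 3/4]$. Add $g-2$ small handles and remove $n$ disks, all away from $P \times \{1/2\}$.
\end{enumerate}
After thickening and an isotopy, we obtain an embedding $\Sigma \times I \subset S^3 - \theta(1)$ which extends the inclusion of $P \times I$.

Let $M(w)$ be obtained from $\Sigma \times I$ by replacing a neighborhood of the boundary of each of our disks by the exterior of the corresponding knot $\pm J$. This is a homology cylinder. Products and inverses in $\mathcal{H}_{g,n}$ are again given by stacking and reflection, so $w \mapsto [M(w)]$ is a homomorphism. The exterior of a locally flat concordance from $\pm J$ to the unknot is a topological homology cobordism, relative to the boundary, from the exterior of $\pm J$ to a solid torus. Hence $M(w)$ is trivial in $\mathcal{H}_{g,n}^{\mathrm{top}}$.

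Let $Z$ be the closure of $S^3 - (\Sigma \times I)$. By construction,
\[
(Z \cup M(w), \theta(1)) \cong (S^3, \theta(w)).
\]
Suppose that $W$ is a smooth homology cobordism from $M(w)$ to $\Sigma \times I$. Then $(Z \times I) \cup W$ is a homology cobordism from $S^3$ to $S^3$, and inside it $\theta(1) \times I$ is a concordance from $\theta(w)$ to $\theta(1)$. By Lemma~\ref{lem:theta}, $w$ is trivial in $F_2$.
\end{proof}

\begin{thebibliography}{DHM}

\bibitem[BI]{BI} K. Boyle and A. Issa, \emph{Equivariant 4-genera of strongly invertible and periodic knots}, J. Topol. \textbf{15} (2022).

\bibitem[Br]{Bredon} G. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[BZ]{BZ} G. Burde and H. Zieschang, \emph{Knots}, de Gruyter, 1985.

\bibitem[CG]{CG} A. Casson and C. Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. \textbf{32}, Part 2 (1978).

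\bibitem[CFK]{CFK} J. C. Cha, S. Friedl, and T. Kim, \emph{The cobordism group of homology cylinders}, Compos. Math. \textbf{147} (2011).

\bibitem[CK]{CK} J. C. Cha and T. Kim, \emph{Covering link calculus and iterated Bing doubles}, Geom. Topol. \textbf{12} (2008).

\bibitem[CO]{CO} T. Cochran and K. Orr, \emph{Not all links are concordant to boundary links}, Ann. of Math. \textbf{138} (1993).

\bibitem[DHM]{DHM} I. Dai, M. Hedden, and A. Mallick, \emph{Corks, involutions, and Heegaard Floer homology}, arXiv:2002.02326.

\bibitem[DMS]{DMS} I. Dai, A. Mallick, and M. Stoffregen, \emph{Equivariant knots and knot Floer homology}, J. Topol. \textbf{16} (2023).

\bibitem[DMT]{DMT} I. Dai, A. Mallick, and M. Taniguchi, \emph{Exotic disks and singular instanton Floer homology}, arXiv:2606.05819.

\bibitem[DP]{DiPrisa} A. Di Prisa, \emph{The equivariant concordance group is not abelian}, Bull. Lond. Math. Soc. \textbf{55} (2023).

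\bibitem[DF]{DF} A. Di Prisa and G. Framba, \emph{Solvability of concordance groups and Milnor invariants}, preprint, 2023.

\bibitem[En]{Endo} H. Endo, \emph{Linear independence of topologically slice knots in the smooth cobordism group}, Topology Appl. \textbf{63} (1995).

\bibitem[FQ]{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[HL]{HL} N. Habegger and X.-S. Lin, \emph{On link concordance and Milnor's $\bar\mu$ invariants}, Bull. London Math. Soc. \textbf{30} (1998).

\bibitem[He]{Hedden} M. Hedden, \emph{Knot Floer homology of Whitehead doubles}, Geom. Topol. \textbf{11} (2007), 2277--2308.

\bibitem[LD]{LeDimet} J.-Y. Le Dimet, \emph{Cobordisme d'enlacements de disques}, M\'em. Soc. Math. France \textbf{32} (1988).

\bibitem[Le]{Levine} J. Levine, \emph{Homology cylinders: an enlargement of the mapping class group}, Algebr. Geom. Topol. \textbf{1} (2001).

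\bibitem[LZ]{LZ} L. Lewark and C. Zibrowius, \emph{Rasmussen invariants of Whitehead doubles and other satellites}, J. Reine Angew. Math. (2024).

\bibitem[LN]{LN} C. Livingston and S. Naik, \emph{Ozsv\'ath--Szab\'o and Rasmussen invariants of doubled knots}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem[OS]{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and the four-ball genus}, Geom. Topol. \textbf{7} (2003), 615--639.

\bibitem[Sa]{Sakuma} M. Sakuma, \emph{On strongly invertible knots}, Algebraic and topological theories (Kinosaki, 1984), Kinokuniya, 1986.

\end{thebibliography}

\end{document}
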